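\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}\newcommand{\C}{\mathbb{C}}
\newcommand{\AK}{\mathcal{AK}}\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\cl}{cl}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{On manifolds supporting distributionally uniquely ergodic flows,
and the case of dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A smooth flow or diffeomorphism is \emph{distributionally uniquely ergodic}
(DUE) if its invariant distributions form a one-dimensional space. We prove
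that a closed connected manifold supports a DUE flow if and only if it has
zero Euler characteristic and is not the Klein bottle. This solves a
classification problem of Flaminio, Forni and Rodriguez Hertz, and disproves
Forni's conjecture for flows in dimension three, where the counterexamples of
Avila, Fayad and Kocsard do not reach. We also show that every closed
$3$-manifold, for instance $S^3$, supports a flow whose time-one map is DUE.
\end{abstract}

\section{Introduction}

A smooth vector field $X$ on a closed manifold $M$ can be studied through the
linear operator $u\mapsto Xu$ on $C^\infty(M)$. The distributions that
annihilate its range are the \emph{invariant distributions} of the flow. They
include the invariant measures, and they are the obstructions to solving the
cohomological equation $Xu=\phi$ approximately. For a diffeomorphism $f$ the
corresponding operator is $u\mapsto u\circ f-u$. A system is called
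\emph{distributionally uniquely ergodic}, or \emph{DUE}, if its invariant
distributions form a line. That line is then spanned by the only invariant
probability measure.

Irrational linear flows on tori are DUE, and so are circle diffeomorphisms
with irrational rotation number \cite{AK11}. Horocycle flows are uniquely
ergodic but not DUE \cite{FF03}. Forni conjectured that only tori carry DUE
systems (\cite{For08}, see \cite{AFK15}). Avila, Fayad and Kocsard
\cite{AFK15} found DUE diffeomorphisms on $\T\times P$, where $P$ is a compact
nilmanifold or a homogeneous space of a compact group, and Karaliolios
\cite{Kar14} found more among quasi-periodic cocycles. By suspension there are
DUE flows on $\T^2\times P$. Flaminio, Forni and Rodriguez Hertz ruled out
homogeneous counterexamples and asked for the classification of the manifolds
that support a DUE flow \cite[Problem~7.1(a)]{FFRH}.

All these examples fiber over a torus, and none is a flow on a $3$-manifold
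other than $\T^3$. There were reasons to expect rigidity in that dimension. A
DUE flow has no periodic orbit, so on $S^3$ it must be a counterexample to the
Seifert conjecture. Moreover, Katok's conjecture holds for closed orientable
$3$-manifolds \cite{For08,Koc09,Mat09}: if $X$ is DUE and has closed range,
then it is conjugate to a Diophantine linear flow on $\T^3$. We show that
nothing of this survives without the closed range.

\begin{thmA}
A closed connected manifold $M$ supports a DUE flow if and only if its Euler
characteristic is zero and $M$ is not the Klein bottle. If $\dim M\geq3$,
every nowhere vanishing vector field is homotopic, through such fields, to a
DUE one.
\end{thmA}

\begin{thmB}
Every closed connected $3$-manifold supports a smooth flow whose time-one map
is DUE. In particular, it supports a DUE diffeomorphism isotopic to the
identity.
\end{thmB}

The flows we construct are not minimal: their invariant measure is supported
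in a ball.

As in \cite{AFK15}, the proof is an Anosov--Katok argument \cite{AK70} in the
category form of Fathi and Herman \cite{FH77}. We approximate by systems for
which a given function is an exact coboundary. The difficulty is that there is
no circle action to start from. We replace it by a degenerate Kuperberg plug,
built from scratch in \S\ref{sec:strategy}, which contains solid tori of
closed orbits. Its mirror symmetry is due to Wilson \cite{Wil66}, and its
self-insertion and radius inequality to K.~Kuperberg \cite{Kup94} (see also
\cite{Ghy95,KK96,HR16}). That such a plug traps an open set of orbits was
observed by Matsumoto \cite{Mat95}.

Two observations then give Theorem A. First, a small perturbation opens part
of the solid tori into a flow box which \emph{every} orbit crosses. Because of
the self-insertion, this includes the closed orbits that remain. Second, the
crossing is so slow that further small perturbations can prescribe the
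integral of a function across the box without changing its holonomy. (Slow
passages also turn small perturbations into large effects in \cite{BGH}.) For
Theorem B one must also cope with the change in the crossing time. This is
done by a general position argument which uses dimension three.

\section{Preliminaries and Notations}

\subsection{Manifolds and functions}

Everything is of class $C^\infty$. The manifold $M$ is closed, connected, of
dimension $n\geq1$, and not necessarily orientable. The words \emph{small} and
\emph{close} refer to the $C^\infty$ topology. We write $\T=\R/\Z$, and
$\varphi^t$ for the flow of $X$. A \emph{cutoff} is a function with values in
$[0,1]$ and compact support in the interior of its domain. We write
$\chi\prec\chi'$ if $\chi'=1$ near $\supp\chi$.

If an open subset of a transversal meets every orbit, then by compactness it
meets every forward and every backward half-orbit within a bounded time.

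\subsection{Coboundaries and distributions}

If $XC^\infty(M)+\C$ is dense, an invariant distribution is determined by its
value on the constants, so $X$ is DUE.

\begin{lemma}\label{lem:timeone}
If $X$ is DUE and $X+2\pi ik$ has dense range for every
$k\in\Z\setminus\{0\}$, then $\varphi^1$ is DUE.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be invariant under $\varphi^1$. The distribution
$\phi\mapsto\int_0^1e^{2\pi ikt}\mathcal D(\phi\circ\varphi^t)\dd t$
annihilates the range of $X+2\pi ik$, so it is zero for $k\neq0$. Hence the
periodic function $t\mapsto\mathcal D(\phi\circ\varphi^t)$ is constant.
\end{proof}

Let $L=X+f$ with $f\in C^\infty(M)$. We call $Lu-\psi$ the \emph{defect} of
$u$ for the equation $Lu=\psi$. Defects can be moved along orbits.

\begin{lemma}\label{lem:transport}
Let $O,\mathcal N\subset M$ be open. Suppose that each point of $\supp\psi$ is
joined to $O$ by a forward or backward orbit segment contained in
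$\mathcal N$. Then there is $u$, supported in $\mathcal N$, such that
$Lu-\psi$ is supported in $O$.
\end{lemma}

\begin{proof}
The function
$e^{tL}\psi=\exp(\int_0^tf\circ\varphi^\tau\dd\tau)\,\psi\circ\varphi^t$ is
supported in $\varphi^{-t}(\supp\psi)$. By a partition of unity we may assume
that these sets lie in $\mathcal N$ for $t$ between $0$ and some $T\in\R$, and
in $O$ for $t=T$. Take $u=-\int_0^Te^{tL}\psi\dd t$.
\end{proof}

\subsection{Closed orbits}

\begin{lemma}\label{lem:closed}
If $n\geq2$, a DUE vector field has neither zeros nor periodic orbits.
\end{lemma}

\begin{proof}
A zero or a periodic orbit would carry the unique invariant probability $\mu$.
The time averages of $\operatorname{div}X$, taken with respect to a smooth
density, converge uniformly to $\int\operatorname{div}X\dd\mu$. This integral
vanishes, because the total volume is constant.

At a zero $z$, the eigenvalues of $DX(z)$ therefore add up to $0$. If
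$\mathfrak m$ is the ideal of functions vanishing at $z$, then $X$ has the
eigenvalue $0$ on $\mathfrak m^n/\mathfrak m^{n+1}$. So it is not onto on
$\mathfrak m/\mathfrak m^{n+1}$, and its cokernel on $n$-jets at $z$ has
dimension at least two. This gives two independent invariant distributions.

For a periodic orbit, the Poincar\'e map $f$ has Jacobian $\pm1$ at its fixed
point. As before, $u\mapsto u\circ f-u$ has a cokernel of dimension at least
two on jets of order $2(n-1)$. Compose with the surjective map that sends
$\phi$ to the jet of its integral up to the first return. Again we get two
independent invariant distributions.
\end{proof}

By the Poincar\'e--Hopf theorem, a DUE flow thus forces zero Euler
characteristic. Every flow without zeros on the Klein bottle has a periodic
orbit \cite{Kne24}, while $\T$ and $\T^2$ carry DUE linear flows. Conversely,
zero Euler characteristic gives a nowhere vanishing field. So \emph{from now
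on $n\geq3$, and $X_0$ is a nowhere vanishing vector field on $M$}.

\subsection{Transverse disks}

The following is standard; see \cite{Ish86} for $n=3$.

\begin{lemma}\label{lem:disk}
There is an embedded closed $(n-1)$-disk, transverse to $X_0$, whose interior
meets every orbit.
\end{lemma}

\begin{proof}
Finitely many transverse disks meet all orbits in their interiors. We make
them disjoint one at a time: cover the next disk by finitely many small disks
that can be slid along the flow off the previous ones, and slide them by
distinct small times. Since $n\geq3$, the resulting disks can be joined into a
tree by disjoint arcs, which leave them tangentially through their boundaries
and are nowhere tangent to $X_0$. Thicken each arc to a thin $1$-handle, along
hyperplanes tangent to the arc and transverse to $X_0$.
\end{proof}

\section{Proof of Theorems A and B: general strategy}\label{sec:strategy}

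\subsection{A flow box inserted in itself}

Write $y=(r,w)\in\R\times\R^{n-3}$ and $x=(s,y)\in\R^{n-1}$. We call $y$ the
\emph{lane} and $r$ the \emph{radius}. Define
\[
\lambda(x)=\bigl(r+|x|^2,\ w/2\bigr)\in\R^{n-2}.
\]
Let $Y$ be a small closed ball centered at $y=0$. Put $A=\T\times Y$ and
$W=A\times[-6,6]$, with coordinates $(\theta,y,h)$. Let
\[
D=\{x:\ |s|\leq\tfrac1{10},\ y\in Y,\ \lambda(x)\in Y\},\qquad
\sigma_\pm(x)=\bigl(s\pm\tfrac13,\lambda(x)\bigr)\in A .
\]
We also regard $D$ as a subset of $A$, through $\theta=s$. Fix
$r_0\in(0,1/4)$ such that
\[
\Lambda=\{y:\ -r_0\leq r\leq0,\ |w|^2\leq|r|/2\}\subset\inte Y,
\]
and let $\ell=\{0\}\times\Lambda\subset D$. If $y\in\Lambda$ and
$(r',w')=\lambda(0,y)$, then $r+r^2\leq r'\leq r/4$ and
$|w'|^2\leq|r|/8\leq|r'|/2$. Hence
\begin{equation}\label{eq:Lambda}
\lambda(0,\cdot)\text{ maps $\Lambda$ into itself, and its iterates tend to
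$0$ uniformly on }\Lambda .
\end{equation}

\begin{lemma}\label{lem:box}
If $Y$ is small enough, there are closed intervals
$I_\pm=\pm I_+\subset\pm(2.7,2.8)$ and an immersion $\iota\colon W\to M$ with
the following properties. Its image lies in a flow box of $X_0$, it sends
vertical segments to positively oriented orbit segments, and:
\begin{enumerate}[(i)]
\item $\iota(\{x\}\times I_\pm)=\iota(\{\sigma_\pm(x)\}\times[-6,6])$ for
$x\in D$, and there are no other double points;
\item every orbit of $X_0$ meets $\iota(\Omega\times\{-6\})$, for a small open
ball $\Omega\subset\T\times\inte\Lambda$ near $\theta=1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first work in $\R^{n-1}\times\R$ with the vertical flow. The map
$\Phi(x)=(s,\lambda(x))$ is an orientation-preserving local diffeomorphism at
$0$. The curve $s\mapsto\Phi^{-1}(s,0)$ meets the axis $y=0$ only at the
origin. As $n\geq3$, there is an embedded closed curve
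$(c,m)\colon\T\to\R^{n-1}\times\R$ such that $c$ is an immersion,
$c^{-1}(0)=\{0,\pm1/3\}$, and for small $s$
\[
(c,m)(s)=\bigl((s,0),0\bigr),\qquad
(c,m)(s\pm\tfrac13)=\bigl(\Phi^{-1}(s,0),\pm\tfrac{11}4\bigr).
\]
Completing $c'$ to a positive frame, we extend $c$ to an immersion
$\pi\colon A\to\R^{n-1}$ with $\pi(s,y)=(s,y)$ and
$\pi(s\pm\frac13,y)=\Phi^{-1}(s,y)$ for small $s$.

Take an arc of $\T$ around $0$ whose image contains no double point of $c$
other than the origin. Let $\nu>0$ be equal to $1$ near $0$ and to a small
constant outside this arc, and set
\[
\iota(\theta,y,h)=\bigl(\pi(\theta,y),\ m(\theta)+\nu(\theta)h\bigr).
\]
On $\{y=0\}$ the only double points come from the vertical segments over
$\theta=\pm1/3$, which are sent into the one over $\theta=0$. By compactness,
for small $Y$ all double points are near these segments. There the formulas
give (i).

Finally, take a flow box of $X_0$ around the disk of Lemma~\ref{lem:disk}.
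Give it coordinates in which it contains $\iota(W)$ and the disk lies in
$\pi(\Omega)\times\{0\}$. This gives (ii).
\end{proof}

We call $D\times I_\pm$ the \emph{slots}.

\subsection{The vector fields $X_V$}

Fix a smooth function $b\colon\R\to\R$ with $b(p+1)=b(p)+1$, $b=0$ on
$[0,1/2]$ and $b'>0$ on $(1/2,1)$. On the lower half $\{h\leq0\}$ of $W$ we
use the coordinates $(p,s,y)$ given by
\[
p=h+3-\theta\in\T,\qquad s=h+3+(b(p)-p).
\]
In them $\partial_h=\partial_p+b'(p)\partial_s$. On the lower slot we have
$p\in(0.1,0.4)$ and $s=\theta$.

Fix a closed ball $Y'\subset\inte Y$ centered at $0$, with
$\Lambda\subset\inte Y'$. Let $\mathcal V$ be the affine Fr\'echet space of
$1$-periodic time-dependent vector fields $V=(V_t)$ on $\R\times Y$ that equal
$\partial_s$ outside $(-1,1)\times\inte Y'$. For $V\in\mathcal V$ define
\[
\hat X_V=\partial_p+b'(p)V_{b(p)}\qquad\text{on }\{h\leq0\}.
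\]
Extend $\hat X_V$ to $W$ so that the reflection $h\mapsto-h$ sends it to
$-\hat X_V$. We transfer the coordinates $(p,x)$ to the upper half by the same
reflection.

The field $\hat X_V$ differs from $\partial_h$ only on the set
$P=\{p\in[1/2,1],\ |s|\leq1\}$, taken in both halves. This set lies in
$\{1\leq|h|\leq5\}$ and misses the slots, so $\iota$ embeds it. After
multiplying $X_0$ by a positive function, we may assume that
$X_0=\iota_*\partial_h$ on $\iota(P)$. Define $X_V=\iota_*\hat X_V$ on
$\iota(P)$ and $X_V=X_0$ elsewhere. This is a smooth nowhere vanishing field,
and $V\mapsto X_V$ is affine and continuous. In particular $X_V$ is homotopic
to $X_0$.

The orbits of $\hat X_V$ in $W$ will be called \emph{formal orbits}. In the
lower half they are the curves $p\mapsto(p,\gamma(b(p)))$, where $\gamma$ is a
trajectory of $V$. Such a curve crosses the slot at $x=\gamma(j)$ whenever
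$j\in\Z$ and $\gamma(j)\in D$. If $\gamma$ runs from $s=-\infty$ to
$s=+\infty$, the formal orbit goes on along its own mirror image, and so joins
$(a,-6)$ to $(a,6)$ for some $a\in A$.

An orbit of $X_V$ follows the image of a formal orbit until the latter enters
a slot, at some $x\in D$. By Lemma~\ref{lem:box}(i) it is then at
$\iota(\sigma_\pm(x),-6)$, and it starts following the formal orbit of that
point. We call this a \emph{detour at $x$} with \emph{entrance point}
$\sigma_\pm(x)$. If the orbit ever arrives at $\iota(\sigma_\pm(x),6)$, it
resumes the first formal orbit.

We define inductively that $a\in A$ is \emph{passing} if the formal orbit of
$(a,-6)$ reaches $(a,6)$ and the entrance points of all its detours are
passing. The orbit of $X_V$ then goes from $\iota(a,-6)$ to $\iota(a,6)$,
completing all the nested detours.

\subsection{The Anosov--Katok space}

We call $V\in\mathcal V$ \emph{admissible}, with constant $\rho>0$, if:
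\begin{enumerate}[({A}1)]
\item on $\{r\leq\rho\}$ we have $V=v(x)\partial_s$, where $v\geq0$ vanishes
on a neighborhood of $\ell$;
\item every trajectory of $V$ in $\{r\geq\rho\}$ runs from $s=-\infty$ to
$s=+\infty$, and the detours of the corresponding formal orbit have entrance
points of larger radius than its own.
\end{enumerate}
For example, $(1-\chi)\partial_s$ is admissible if $\chi$ is a cutoff on
$(-1,1)\times Y'$ equal to $1$ near $\ell$. The zero set $Z$ of $v$ is a
compact subset of $\{r<\rho\}$.

There is $c_0>0$ with the following property:
\begin{equation}\label{eq:gap}
\parbox{0.8\textwidth}{if a formal orbit meets the bottom or the top of $W$ at
radius $r$, all its detours have entrance points of radius at least $r+c_0$.}
\end{equation}
For $r\geq\rho$ this follows from (A2) and compactness. For $r\leq\rho$ the
lane is constant and a detour at $x$ raises the radius by $|x|^2$. This is
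bounded below, since $x\notin Z$ and $Z$ is a neighborhood of $0$. By
descending induction on the radius, all points of $A$ with $r\geq\rho$ are
passing.

Our space of flows is the Baire space
\[
\AK=\cl\{V\in\mathcal V:\ V\text{ admissible}\}\times C^\infty(M,\R_{>0}),
\]
where $(V,g)$ stands for the vector field $X_V/g$. For admissible $V$, the
formal orbit $x\equiv0$ is periodic, so a forward orbit of $X_V$ that starts
on it stays in $\iota(W)$. This passes to the closure. Hence every flow in
$\AK$ has an invariant measure supported in $\iota(W)$.

Theorems A and B follow from

\begin{theorem}\label{thm:generic}
For generic $(V,g)\in\AK$ the flow of $X_V/g$ is DUE. If $n=3$, so is its
time-one map.
\end{theorem}

Sections \ref{sec:untwisted} and \ref{sec:twisted} prove the next two lemmas.
In both, $V$ is admissible, $g>0$, and $\phi\in C^\infty(M,\R)$.

\begin{lemma}\label{lem:untwisted}
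There are an admissible $V'$, a constant $c$ and a function $u$ such that
$V'-V$ and $X_{V'}u+cg-\phi$ are as small as we wish.
\end{lemma}

\begin{lemma}\label{lem:twisted}
Let $n=3$ and $k\in\Z\setminus\{0\}$. There are an admissible $V'$ and
functions $g'>0$ and $u$ such that $V'-V$, $g'-g$ and
$(X_{V'}+2\pi ikg')u-\phi$ are as small as we wish.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $(\phi_j)$ be a dense sequence in $C^\infty(M,\R)$, with each term
repeated infinitely often. The set
\[
\{(V,g)\in\AK:\ \|X_Vu+cg-\phi_j\|_{C^j}<1/j\ \text{ for some }u,c\}
\]
is open, and it is dense by Lemma~\ref{lem:untwisted}. If $(V,g)$ lies in all
these sets and $X=X_V/g$, then $XC^\infty(M)+\C$ is dense, so $X$ is DUE. For
$n=3$, Lemma~\ref{lem:twisted} shows in the same way that generically every
$X+2\pi ik$ with $k\neq0$ has dense range. Then Lemma~\ref{lem:timeone}
applies.
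\end{proof}

\section{Releasing and slowing down}

\subsection{Prepared fields}\label{sec:prepared}

Let $V$ be admissible with constant $\rho$, and let $q=(s_1,y_1)$ with
$y_1=(r_1,0)$ and $r_1>0$. We say that $V$ is \emph{prepared at $q$} if it
vanishes on a box
\[
\Pi=[-s_*,s_*]\times\{|y|\leq\rho/2\}\subset D,\qquad \rho<s_*^2,
\]
if $q\in\inte\Pi$, and if $\lambda(q)$ has radius greater than $\rho$.

Every admissible $V$ is a limit of prepared fields. Indeed, take $s_*$ small
and $\rho_1<\min(\rho,s_*^2/4)$. Add to $V$ a small nonnegative multiple of
$\partial_s$, supported in $\{\rho_1/2<r<\rho\}$ and positive on
$Z\cap\{r\geq\rho_1\}$. The result is admissible with constant $\rho_1$, and
prepared at $(-s_*/2,(\rho_1/4,0))$.

Let $V$ be prepared at $q$. Take a closed box $Q\subset\Pi$ around $q$ on
which $\lambda$ has radius greater than $\rho$. For $x\in Q$ the formal orbits
over $x$, in the lower and in the upper half, are periodic. Each has one
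detour, which is passing and stays in $\{r\geq\rho\}$. So we get periodic
orbits $\gamma^-(x)$ and $\gamma^+(x)$ of $X_V$. They fill two disjoint solid
tori $\mathcal T^\pm\cong\T\times Q$. The \emph{active part} of
$\mathcal T^\pm$ is the image of $\{p\in[1/2,1],\ x\in Q\}$ in the
corresponding half.

For a function $f$ on $\mathcal T^-\cup\mathcal T^+$, let
$\Psi^\pm(x)=\int_{\gamma^\pm(x)}f$. A function on $\mathcal T^\pm$ with zero
integral on each orbit is a coboundary. Hence there is $u_0\in C^\infty(M)$
with
\begin{equation}\label{eq:normal}
f-X_Vu_0=\begin{cases}
b'(p)\Psi^\pm(x)&\text{on the active part of }\mathcal T^\pm,\\
0&\text{on the rest of }\mathcal T^\pm.\end{cases}
\end{equation}

A \emph{zone} is a set $Q_1\subset\inte Q$ of the form
$(\text{interval})\times Y_1$ in coordinates $(\zeta,y)$ with
$\partial_s\zeta>0$. Here $Y_1$ is a closed ball centered at $y_1$, so small
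that $r>0$ on it and
\begin{equation}\label{eq:Y1}
\min\nolimits_{Y_1}(r+r^2)>\max\nolimits_{Y_1}r .
\end{equation}
A \emph{release} is a field $V+\epsilon\omega\partial_s\in\mathcal V$, where
$\epsilon>0$ and the function $\omega(x)\geq0$ satisfies:
\begin{itemize}
\item $\omega$ is supported in $\{r<\rho\}$ and vanishes near $\ell$;
\item $\omega>0$ on $Z\cap\{r\geq\rho'\}$, for some $0<\rho'<\min_{Y_1}r$;
\item $\omega\partial_s=\partial_\zeta$ on $Q_1$.
\end{itemize}
A \emph{modification} of a release is a field $V'\in\mathcal V$ that differs
from it only over a compact subset of $\inte Q_1$, and whose trajectories in
the lanes $Y_1$ still run from $s=-\infty$ to $s=+\infty$. By \eqref{eq:Y1},
releases and their modifications are admissible with constant $\rho'$.

For a release, all points of $\T\times Y_1$ are passing, and by \eqref{eq:Y1}
their detours avoid the lanes $Y_1$. So the orbit segments from $\iota(a,-6)$
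to $\iota(a,6)$, $a\in\T\times Y_1$, form an embedded flow box $B$. A
modification changes $X_V$ only in a compact subset of $\inte B$, and these
points remain passing. Thus \emph{for every modification, $B$ is a flow box
with the same entrance, the same exit and the same holonomy.}

Let $V'$ be a modification. On $\mathcal T^\pm$, the fields $X_{V'}$ and $X_V$
differ only in the active part. Suppose that $X_{V'}U$ equals the function
\eqref{eq:normal} on the part of $\mathcal T^\pm$ over $Q_1$. Then $U$ is
constant along the inactive arcs. So, setting $t=b(p)$ on the active parts, it
induces two functions $U^\pm(t,x)$ on $\T\times Q_1$. They satisfy
\begin{equation}\label{eq:U}
(\partial_t+V')U^\pm=\mp\Psi^\pm ,
\end{equation}
the signs reflecting that the upper half is run backwards. They are smooth for
$t\notin\Z$, and hence everywhere by \eqref{eq:U}.

\subsection{A section that meets every orbit}

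\begin{lemma}\label{lem:meet}
Let $K\subset\inte Y_1$ be a closed ball centered at $y_1$, and let
$\Sigma=\iota(\T\times\inte K\times\{-6\})$. One can choose $\omega$ so that,
for all small $\epsilon$, every orbit of the release, and of each of its
modifications, meets $\Sigma$.
\end{lemma}

\begin{proof}
Modifications preserve the holonomy of $B$, so it is enough to treat the
release.

We have $\lambda(-\sqrt{r_1},0)=y_1$ and $\sqrt{r_1}<s_*$. Choose a compact
interval $J\subset(-s_*,0)$ around $-\sqrt{r_1}$ and an open neighborhood
$Y_0$ of $0$ such that $J\times Y_0\subset\Pi$ and
$\lambda(J\times Y_0)\subset\inte K$. By \eqref{eq:Lambda} there are $m\geq1$
and $\delta>0$, with $J\subset(-\infty,-\delta)$, such that every sequence
\begin{equation}\label{eq:chain}
y^{(j+1)}=\lambda(s^{(j)},y^{(j)}),\qquad|s^{(j)}|\leq\delta,\qquad
\dist(y^{(0)},\Lambda)\leq\delta,
\end{equation}
satisfies $y^{(m)}\in Y_0$ and
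$[-\delta,\delta]\times\{y^{(j)}\}\subset Z\cap D$ for $0\leq j\leq m$.

Call $x$ \emph{critical} if $|s|<\delta$ and $\dist(y,\Lambda)<\delta$.
Decreasing $\delta$, we may assume that no critical point has its lane in
$Y_1$. Choose $\omega$ positive at all noncritical points of $Z$. Take
$\epsilon$ so small that the speed of the release on $Z$ is less than $\delta$
and $|J|/2$. Then a formal orbit that enters in a lane $y^{(j)}$ as above has
a detour with $|s|<\delta$. One that enters in a lane of $Y_0$ has a detour
with $s\in J$.

Call a forward orbit \emph{bad} if it avoids $\Sigma$, and call $a\in A$ bad
if the forward orbit of $\iota(a,-6)$ is. We claim:
\begin{quote}
$(*)$ a bad orbit makes no detour at a critical point whose entrance point is
passing.
\end{quote}
Otherwise all the detours nested in this one are completed. Among them we find
a chain \eqref{eq:chain}, followed by a detour at a point of $J\times Y_0$.
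The entrance point of this last detour is in $\Sigma$.

A forward formal half-orbit that never reaches the top of $W$ lies over a zero
of the release or converges to one. So it has detours at critical points, and
$(*)$ gives:
\begin{quote}
$(**)$ if a bad orbit follows a formal half-orbit, and the detours it makes
from it have passing entrance points, then it follows it up to the top of $W$.
\end{quote}
The detours made by a bad orbit have bad entrance points. By $(**)$,
\eqref{eq:gap} and descending induction on the radius, all bad points of $A$
are passing. So $(**)$ always applies.

A bad orbit that starts in $\iota(W)$ therefore arrives at some $\iota(a,6)$.
If this point is at the top of a slot, the orbit resumes another formal
half-orbit. It reaches the top of that one too, at a radius smaller by at
least $c_0$. So after finitely many steps it leaves $\iota(W)$.

From then on it follows an orbit of $X_0$, crossing $\iota(W)$ through passing
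points. By Lemma~\ref{lem:box}(ii) it eventually enters through a point of
$\Omega$. That point is bad, hence passing, and its formal orbit has a detour
at a critical point. This contradicts $(*)$, so there is no bad orbit.
\end{proof}

\subsection{Blocks}

The next lemma is the source of all our perturbations. It slows the
trajectories down at two places, and shifts their radius very slightly at one
of the two.

\begin{lemma}\label{lem:block}
Let $\zeta_0\geq0$, $\epsilon>0$, and let $\chi$ be a cutoff on $Y_1$. Let
$\mathcal F$ be a bounded set of real functions on $\T\times Y_1$, supported
in a fixed compact subset of $\T\times\inte\{\chi=1\}$. There is a sequence of
functions $\tau_j$ on $Y_1$, with $\tau_j-6/\epsilon$ a constant integer on
$\{\chi=1\}$, such that the following holds. For large $j$ and each
$F\in\mathcal F$ there is a $1$-periodic field $V_j$ on
$[\zeta_0-3,\zeta_0+3]\times Y_1$ satisfying:
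\begin{enumerate}[(i)]
\item $V_j=\epsilon\partial_\zeta$ near the boundary and where $\chi=0$, and
$V_j$ is an autonomous multiple of $\partial_\zeta$ where $\chi<1$;
\item the trajectory that enters at time $\vartheta$ in the lane $y$ leaves at
time $\vartheta+\tau_j(y)$ in the same lane, and along it
\[
\int(1+r(t))\,\zeta(t)\dd t=(1+r)\,\zeta_0\,\tau_j(y)+F(\vartheta,y);
\]
\item for each $l$ we have $\|V_j\|_{C^l}\leq C_l\,\epsilon$ when $j$ is
large, where $C_l$ depends only on $l$ and $\chi$.
\end{enumerate}
\end{lemma}

We call $V_j$ a \emph{block} at $\zeta_0$ with data $(\chi,F)$. We always take
$j$ as large as needed.

\begin{proof}
Let $\alpha(\zeta)$ be a cutoff that is symmetric about $\zeta_0$, supported
in $1\leq|\zeta-\zeta_0|\leq2$, and equal to $1$ on some interval. Let $\beta$
be a cutoff supported in $(\zeta_0,\zeta_0+3)$ and equal to $1$ on
$[\zeta_0+1,\zeta_0+2]$. For $0\leq\mu<1$ put
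\[
v=\epsilon\bigl(1-\mu\,\alpha(\zeta)\chi(y)\bigr),\qquad
\tau(y)=\int\frac{\dd\zeta}v .
\]
On $\{\chi=1\}$, the numbers $\tau$ and $\int\zeta\beta\dd\zeta/v$ do not
depend on $y$, and tend to $+\infty$ as $\mu\to1$. Let $\eta$ be the inverse
of the second one. Choose $\mu_j\to1$ so that $\tau-6/\epsilon$ is an integer
there.

The entry time
$\vartheta=t-\int_{\zeta_0-3}^\zeta\dd\zeta/v\in\T$ is a first integral of
$\partial_t+v\partial_\zeta$. It does not depend on $y$ on $\{\chi=1\}$. For
small $\eta$, the map
\[
H(t,\zeta,r,w)=\bigl(t,\zeta,\ r+\eta\,\beta(\zeta)F(\vartheta,y),\ w\bigr)
\]
is therefore a diffeomorphism supported over $\{\chi=1\}$. Define $V_j$ by
$\partial_t+V_j=H_*(\partial_t+v\partial_\zeta)$, that is,
\[
V_j=v\,\partial_\zeta+\eta\,v\,\beta'(\zeta)\,
\bigl(F(\vartheta,y)\circ H^{-1}\bigr)\,\partial_r .
\]
Where $\beta'\neq0$ we have $v=\epsilon$, and $\vartheta$ is
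$t-\zeta/\epsilon$ plus a locally constant function. So the second term tends
to $0$ as $j\to\infty$, uniformly on $\mathcal F$. The first term is
$O(\epsilon)$ uniformly in $\mu$. This proves (iii), and (i) is clear.

The trajectories of $V_j$ are the images under $H$ of those of
$v\partial_\zeta$. So the integral in (ii) equals
\[
(1+r)\int\frac{\zeta\dd\zeta}v+\eta F\int\frac{\zeta\beta\dd\zeta}v
=(1+r)\zeta_0\tau+F,
\]
by the symmetry of $v$ and the choice of $\eta$.
\end{proof}

\section{The untwisted case}\label{sec:untwisted}

\subsection{Integrals across $B$}\label{sec:integrals}

Let $V$ be prepared at $q$, let $f$ be a real function on $M$, and put
$\Psi=\Psi^-+\Psi^+$. We may add to $f$ an arbitrarily small multiple of
$b'(p)(s-s_1)\chi(x)$ on the lower active part, with $\chi$ a cutoff equal to
$1$ near $q$. In this way we arrange $\partial_s\Psi(q)\neq0$ without changing
$\Psi(q)$. For a suitable small $\kappa\neq0$, the relation
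\[
\Psi=\Psi(q)+\kappa(1+r)\zeta
\]
then defines a coordinate $\zeta$ and a zone
$Q_1=\{|\zeta|\leq10\}\times Y_1$. Let $\psi=f-X_Vu_0$, with $u_0$ as in
\eqref{eq:normal}.

Given a modification $V'$ of a release, solve $X_{V'}U=\psi$ in $B$ and put
$G=U^+-U^-$. Thus $G(t,x)$ is the integral of $\psi$ along the orbit between
its lower and its upper passage through $(t,x)$. Let $G_z$ be the restriction
of $G$ to $\{\zeta=z\}\cong\T\times Y_1$. It depends only on the restriction
of $V'$ to $\{\zeta\geq z\}$.

If the modification is supported in $\{\zeta>-3\}$, the integral of $\psi$
across $B$, starting from $a\in\T\times Y_1$, is
\begin{equation}\label{eq:across}
I(a)+G_{-3}(\xi(a)).
\end{equation}
Here the function $I$ and the lane-preserving diffeomorphism $\xi$ do not
depend on the modification. If there is a block at $\zeta_0$, then
\eqref{eq:U} and Lemma~\ref{lem:block} give
\begin{multline}\label{eq:G}
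G_{\zeta_0-3}(\vartheta,y)=G_{\zeta_0+3}(\vartheta+\tau(y),y)\\
+\bigl(\Psi(q)+\kappa(1+r)\zeta_0\bigr)\tau(y)+\kappa F(\vartheta,y),
\end{multline}
where $\tau=\tau_j$. If the field is $\epsilon\partial_\zeta$ there, the same
holds with $\tau=6/\epsilon$ and $F=0$.

\subsection{Proof of Lemma~\ref{lem:untwisted}}

We may assume that $V$ is prepared. Choose $c$ so that $f=\phi-cg$ has
$\Psi(q)=0$. After an arbitrarily small change of $\phi$, we are in the
setting of \S\ref{sec:integrals}. Fix a ball $K$ as in Lemma~\ref{lem:meet},
and cutoffs $\chi_1\prec\chi_2\prec\chi_3$ on $Y_1$ with $\chi_1=1$ near $K$.
Take the release given by that lemma, with $\epsilon$ small.

First insert a block at $\zeta_0=6$ with data $(\chi_3,F)$, where
\[
\kappa F(\vartheta,y)=-\chi_2(y)\,G_9(\vartheta+6/\epsilon,y).
\]
Call the resulting field $V_1$. By \eqref{eq:G}, its function $G_3$ does not
depend on $\vartheta$ on $\supp\chi_1$.

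Let $O$ be the interior of the part of $B$ that starts from $\T\times K$. By
Lemmas \ref{lem:meet} and \ref{lem:transport}, there is $u_1\in C^\infty(M)$
such that $X_{V_1}u_1-\psi$ is supported in $O$. So the increment of $u_1$
across $B$, minus the integral of $\psi$ across $B$, is a function $F_1$
supported in $\T\times K$.

Now insert a second block at $\zeta_0=0$, with data
$(\chi_1,\kappa^{-1}F_1\circ\xi^{-1})$, and call the result $V'$. In
\eqref{eq:G} the middle term is zero. The first term is unaffected, because
$\tau$ changes only on $\supp\chi_1$, where $G_3$ does not depend on
$\vartheta$. By \eqref{eq:across}, the integral of $\psi$ across $B$ changes
by exactly $F_1$.

Let $u'$ solve $X_{V'}u'=\psi$ in $B$, with $u'=u_1$ on the entrance. Then
$u'=u_1$ on the exit as well. Near $\partial B$ the two functions solve the
same equation, so they agree there. Extending $u'$ by $u_1$, we get a smooth
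solution of $X_{V'}u'=\psi$ on all of $M$. Hence
\[
X_{V'}(u'+u_0)+cg-\phi=(X_{V'}-X_V)u_0 .
\]
The function $u_0$, the function $\omega$ and the cutoffs were all chosen
before $\epsilon$. By Lemma~\ref{lem:block}(iii), both $V'-V$ and the
right-hand side are $O(\epsilon)$ in any prescribed $C^l$ norm. \qed

\medskip
This completes the proof of Theorem A.

\section{The twisted case}\label{sec:twisted}

In this section $n=3$, so $y=r$.

\subsection{Integer periods}

\begin{lemma}\label{lem:integer}
Every pair $(V,g)$ with $V$ admissible is a limit of pairs $(V',g')$ with the
following property. The field $V'$ is prepared at some point $q'$, and
$\int_{\gamma^\pm(x)}g'$ is a constant integer for $x$ near $q'$.
\end{lemma}

\begin{proof}
Assume that $V$ is prepared at $q$, and apply \S\ref{sec:integrals} to $f=g$,
after a small change of $g$. Take a release with $\epsilon$ small and with
$\omega=0$ on $\{r\leq\rho'/2\}$. Choose $q'=(s',r')$ with $0<r'<\rho'/2$ and
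$\lambda(q')=r_1$. The release and its modifications are prepared at $q'$. For
$x$ near $q'$, their periodic orbit $\gamma^\pm(x)$ crosses $B$ exactly once,
entering at $\sigma_\pm(x)$.

Let $\Xi^\pm(x)$ be the integral of $\psi$ over this orbit for the release.
Insert a block at $\zeta_0=0$ with data $(\chi,F)$, where $\chi=1$ near $r_1$.
By \eqref{eq:across} and \eqref{eq:G}, the integral becomes
\[
\Xi^\pm(x)+\Psi(q)\,(\tau_j(r_1)-6/\epsilon)+\kappa F(\xi(\sigma_\pm(x))).
\]
The maps $\sigma_\pm$ are embeddings with disjoint images. So we can choose
$F$ with $\kappa F\circ\xi\circ\sigma_\pm=\nu-\Xi^\pm$ near $q'$, where
$\nu\in[0,1]$ makes the total an integer. These functions $F$ form a bounded
set.

Let $V'$ be the resulting field, and put
\[
g'=\psi+X_{V'}u_0=g+(X_{V'}-X_V)u_0 .
\]
It is close to $g$, and it has the same integrals as $\psi$ over the periodic
orbits of $X_{V'}$.
\end{proof}

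\subsection{Groups of blocks}

We begin the proof of Lemma~\ref{lem:twisted}. By Lemma~\ref{lem:integer}, we
may assume that $V$ is prepared at $q$ and that $g$ has a constant integer
integral over the orbits in $\mathcal T^\pm$. Then there is a smooth
$\Theta\colon\mathcal T^-\cup\mathcal T^+\to\T$ with $X_V\Theta=g$. Put
$E=e^{2\pi ik\Theta}$, and let $\Psi^\pm$ be the integrals of $f=E\phi$ over
the orbits $\gamma^\pm(x)$. After a small complex change of $\phi$, we may
assume that $\Psi^\pm(q)\neq0$.

We are free to add to $\Theta$ any real function of $x$, separately on
$\mathcal T^-$ and $\mathcal T^+$. So we can prescribe the arguments of
$\Psi^-$ and $\Psi^+$ near $q$. We use this freedom as follows.

Take a zone $Q_1$, in the coordinates $(s,r)$, so small that $|\Psi^-|$ and
$|\Psi^+|$ are nearly constant on it. Inside the right half of its
$s$-interval choose $36$ disjoint closed intervals of equal length. Identify
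each of them with $[-3,3]$ by an increasing affine coordinate $\zeta$. Divide
them, from left to right, into three \emph{groups}
$\mathcal G_1,\mathcal G_2,\mathcal G_3$. Each group consists of four
\emph{triples} of intervals.

Let $a_1,a_2,a_3$ be close to a common positive value and let $z\in\C$ be
small. By the implicit function theorem, the equation
$a_1e^{i\alpha_1}+a_2e^{i\alpha_2}+a_3=z$ has a solution
$(\alpha_1,\alpha_2)$ near $(2\pi/3,-2\pi/3)$, depending smoothly on the data.
So we can choose $\Theta$ with the following property. On each triple, the
values of $(\Psi^-,\Psi^+)$ at the three points with coordinates $(\zeta,r)$
add up to
\begin{equation}\label{eq:triple}
\kappa(1+r)\zeta\cdot e .
\end{equation}
Here $\kappa>0$ is small, and $e$ equals $(1,0)$, $(i,0)$, $(0,1)$, $(0,i)$ on
the four triples of each group.

Fix a cutoff $\chi_0$ on $\mathcal T^-\cup\mathcal T^+$ that equals $1$ over
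$Q_1$. For $V'$ close to $V$, define
\[
g_{V'}=g+\chi_0\,(X_{V'}-X_V)\Theta,\qquad L_{V'}=X_{V'}+2\pi ik\,g_{V'} .
\]
Over $Q_1$ we have $X_{V'}\Theta=g_{V'}$, and so $X_{V'}(Eu)=E\,L_{V'}u$. By
\eqref{eq:normal} there is $u_0\in C^\infty(M)$ such that, for
$\psi=\phi-L_Vu_0$, the function $E\psi$ has the form \eqref{eq:normal}.

\emph{It is enough to find modifications $V'$ of releases, arbitrarily close
to $V$, for which $L_{V'}u=\psi$ has a solution on $M$.} Indeed, then
$L_{V'}(u+u_0)-\phi=(L_{V'}-L_V)u_0$ is small, and so is $g_{V'}-g$. For a
solution $u$ over the zone, we write $U^\pm$ for the functions induced by
$U=Eu$. They satisfy \eqref{eq:U}.

\begin{lemma}\label{lem:group}
Suppose that the field is $\epsilon'\partial_s$ over a group, in the lanes of
an interval $K_2\subset Y_1$. Let $\chi$ be a cutoff on $K_2$, and let
$F^\pm$ be complex functions supported in $\T\times\inte\{\chi=1\}$. We can
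modify the field over the group, in the lanes $\supp\chi$, so that:
\begin{enumerate}[(i)]
\item each trajectory leaves the group in the lane in which it entered, and on
$\{\chi=1\}$ its crossing time is unchanged modulo $1$;
\item along the trajectory that enters at $(\vartheta,r)$ we have
$\int\Psi^\pm\dd t=\Gamma^\pm(r)+F^\pm(\vartheta,r)$, where $\Gamma^\pm(r)$
are the same integrals before the modification;
\item the change is $O(\epsilon')$ in any prescribed $C^l$ norm, with a
constant that does not depend on $F^\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the three intervals of a triple insert the same block, with $\zeta_0=0$ and
data $(\chi,F)$. Translate the second and third copies in time by the constant
delays with which the trajectories in $\{\chi=1\}$ reach them. In the other
lanes the block is autonomous. So every trajectory describes the same curve,
at the same speed, in the three intervals.

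By \eqref{eq:triple} and Lemma~\ref{lem:block}, the triple contributes
$\kappa F\cdot e$ to the integral of $(\Psi^-,\Psi^+)$. Before the
modification it contributed $0$. The gaps between the intervals contribute a
function of $r$, which is unchanged. Now choose the four functions $\kappa F$
to be the real and imaginary parts of $F^-$ and $F^+$, suitably translated in
$\vartheta$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:twisted}}

We want to remove a defect by modifying $\mathcal G_2$. This alters the
crossing time in the lanes where the cutoff passes from $1$ to $0$. We first
use $\mathcal G_1$ and $\mathcal G_3$ to make the solution insensitive to that
alteration.

Fix intervals $K\subset K_0\subset K_1\subset K_2\subset Y_1$ centered at
$r_1$, each in the interior of the next. Take the release and the section
$\Sigma$ of Lemma~\ref{lem:meet}, with $\epsilon$ small. We identify the
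entrance of $B$ with $\T\times Y_1$.

\medskip\noindent\emph{Step 1: general position.} Let $R$ be a function on
$\T\times Y_1$ that is close to $r$ and equal to $r$ near the boundary. By a
small modification in the left half of the zone, we can make the trajectory
that starts from $a$ continue in the lane $R(a)$. To do so, conjugate by a map
$H$ as in Lemma~\ref{lem:block}, with $\mu=0$ and with $\beta$ going from $0$
to $1$. We take $R$ so close to $r$ that $\Sigma\subset R^{-1}(\inte K_0)$.

Call \emph{link} a nontrivial orbit segment that avoids $\Sigma$ and has both
ends on the entrance of $B$. Its successive points on the entrance do not
depend on the modification. Links have bounded duration and form a compact
family. So their pairs of endpoints lie on finitely many graphs of holonomy
maps. The two ends of a link are distinct, because every periodic orbit meets
$\Sigma$. Hence the values of $R$ at the two ends can be varied independently.

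By the transversality theorem we can choose $R$ so that, on each of these
two-dimensional graphs, the map $(a,a')\mapsto(R(a),R(a'))$ is transverse to
the four points of $\partial K_1\times\partial K_1$. Then only finitely many
links have both ends on $C=R^{-1}(\partial K_1)$. They meet the entrance in a
finite set $\mathcal Z$.

Let $S\subset\inte K_2\setminus K_0$ be the union of two small closed
intervals around the points of $\partial K_1$, with
$\partial S\cap R(\mathcal Z)=\emptyset$. For every
$a\in R^{-1}(\partial S)$, the forward or the backward orbit of $a$ reaches
$\Sigma$ without meeting $C$. Otherwise $a$ would belong to $\mathcal Z$. By
compactness there are disjoint closed neighborhoods $N_1\subset\inte S$ of
$\partial K_1$ and $N_2\subset\inte K_2\setminus K_0$ of $\partial S$ such
that
\begin{equation}\label{eq:avoid}
\parbox{0.8\textwidth}{every point of $R^{-1}(N_2)$ is joined to $\Sigma$ by a
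forward or backward orbit segment that avoids $R^{-1}(N_1)$.}
\end{equation}
This remains true after any further modification. Choose cutoffs $\chi$ and
$\chi'$ such that $\chi=1$ on $S$, $\supp\chi\subset S\cup\inte N_2$,
$\chi'=1$ on $K_1$, and $\supp\chi'\subset K_1\cup\inte N_1$.

These cutoffs were chosen after $\epsilon$, so we slow down once more. Let
$\alpha$ be a cutoff on the right half of the zone, fixed in advance, that
equals $1$ over the three groups in the lanes $K_2$. Multiply the field by
$1-\mu\alpha$. This change is $O(\epsilon)$ uniformly in $\mu<1$. It makes the
speed $\epsilon'$ over the groups as small as we wish. So we may assume that
the modifications of Lemma~\ref{lem:group} with cutoffs $\chi$ and $\chi'$ are
small. Call the current field $V_1$.

For $N\subset Y_1$, let $B_N$ be the part of $B$ that starts from $R^{-1}(N)$.
Its orbits cross the groups in the lanes $N$. Put $O=\inte B_{K_0}$. By
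Lemma~\ref{lem:transport} there is $u_1$ such that $L_{V_1}u_1-\psi$ is
supported in $O$.

\medskip\noindent\emph{Step 2: clearing the lanes $N_1$.} An orbit in $B$ goes
through $\mathcal G_1,\mathcal G_2,\mathcal G_3$ in the lower half, and then
through $\mathcal G_3,\mathcal G_2,\mathcal G_1$ in the upper half. Modify
$\mathcal G_1$ and $\mathcal G_3$ by Lemma~\ref{lem:group}, with cutoff
$\chi$, and call the result $V_2$. In $B_{\supp\chi}$, solve $L_{V_2}u=\psi$
with the entrance values of $u_1$.

In the lanes $\{\chi=1\}$ the orbits outside these two groups are unchanged,
by Lemma~\ref{lem:group}(i). So each function $F^\pm$ changes the later values
of $u$ along an orbit by a fixed nowhere vanishing multiple of itself. We can
therefore make three successive choices, all supported over $\inte S$:
\begin{itemize}
\item $F^-$ in $\mathcal G_1$, so that in the lanes $N_1$ we have $U^-=0$
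where the orbits enter $\mathcal G_2$ in the lower half;
\item $F^-$ in $\mathcal G_3$, so that in the lanes $N_1$ we have $U^+=0$
where they enter $\mathcal G_2$ in the upper half;
\item $F^+$ in $\mathcal G_1$, so that $u=u_1$ on the exit of $B$ in the lanes
$\{\chi=1\}$.
\end{itemize}
We take $F^+=0$ in $\mathcal G_3$.

On the exit, $u$ and $u_1$ can now differ only in the lanes where $0<\chi<1$.
Glue them with a cutoff near the exit. This gives a function on $M$ whose
defect is supported in $O\cup B_{N_2}$. By \eqref{eq:avoid} and
Lemma~\ref{lem:transport}, with $\mathcal N=M\setminus B_{N_1}$, we can move
the defect from $B_{N_2}$ into $O$ without changing the function on
$B_{N_1}$. We obtain $u_2\in C^\infty(M)$ such that $L_{V_2}u_2-\psi$ is
supported in $O$, and such that the first two conditions above still hold.

\medskip\noindent\emph{Step 3: removing the defect.} Modify $\mathcal G_2$ by
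Lemma~\ref{lem:group}, with cutoff $\chi'$ and $F^-=0$, and call the result
$V'$. Solve $L_{V'}u=\psi$ in $B$ with the entrance values of $u_2$. We
compare $u$ and $u_2$ on the exit.

In the lanes where $\chi'=1$, take first $F^+=0$. The exit values of $u$ are
then those of the solution for $V_2$. They differ from $u_2$ by a function
supported over $K_0$. We choose $F^+$, supported over $K_0$, to cancel this
difference.

In the lanes where $\chi'=0$ nothing has changed and there is no defect, so
$u=u_2$.

The remaining lanes lie in $N_1$. In such a lane $r$, the function $U^-$
vanishes on the whole circle where the orbits enter $\mathcal G_2$. By
\eqref{eq:U} and Lemma~\ref{lem:group}(ii), it equals the constant
$\Gamma^-(r)$ on the whole circle where they leave, whatever the crossing time
is. The same is true for $u_2$. So $u=u_2$ until the orbits enter
$\mathcal G_2$ in the upper half. There $U^+=0$, and the same argument
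applies. Hence $u=u_2$ on the exit in these lanes too.

Thus $u=u_2$ on the whole exit, and therefore near $\partial B$. Extending $u$
by $u_2$, we get a smooth solution of $L_{V'}u=\psi$ on $M$. Since $V'$ is as
close to $V$ as we wish, this proves Lemma~\ref{lem:twisted}, and with it
Theorem~B. \qed

\end{document}
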